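\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tO}{\widetilde O}
\renewcommand{\epsilon}{\varepsilon}

\title{The critical parameter of the random loop model in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the random loop model with crosses and double bars, without loop weight, on $\Z^d$.
It contains the interchange process as a special case.
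Bj\"ornberg and Ueltschi computed its critical parameter to second order on regular trees of large degree, and asked whether the same expansion holds on the lattice.
We prove that it does, with an error of order $d^{-3}$ up to a power of $\log d$, uniformly in the proportion of crosses.
\end{abstract}

\section{Introduction and main results}

\subsection{Setting}

\paragraph{Links and loops.}
Let $d\ge1$, $\beta>0$ and $u\in[0,1]$.
Each edge of $\Z^d$ carries an independent Poisson process of intensity $1$ on the circle $\R/\beta\Z$.
Its points are called \emph{links}.
Independently of everything else, a link is a \emph{cross} with probability $u$ and a \emph{double bar} with probability $1-u$.

Start from a point of $\Z^d\times(\R/\beta\Z)$ and move along the circle of the current site.
On meeting a link of an incident edge, jump to the other endpoint of that edge.
Keep the direction of motion if the link is a cross, and reverse it if the link is a double bar.
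This rule splits $\Z^d\times(\R/\beta\Z)$ into trajectories called \emph{loops}, which may be closed or infinite.

For $u=1$ the loops are the cycles of the interchange process \cite{Harris}.
With an additional weight $2$ per loop, which we do not consider, the model represents quantum Heisenberg systems \cite{Toth,AN,Ueltschi}.

\paragraph{The critical parameter.}
Let $\Theta(\beta,u,d)$ be the probability that the loop of $(0,0)$ is infinite.
It is also the limit of the probability that this loop reaches the boundary of a large box.
By ergodicity, the probability that an infinite loop exists is $1$ if $\Theta>0$ and $0$ otherwise.
Set
\[
\beta_c(u,d)=\inf\{\beta>0:\Theta(\beta,u,d)>0\}.
\]
Adding a link can split a loop, so the natural coupling gives no monotonicity in $\beta$.

\paragraph{Comparison with bond percolation.}
The edges that carry a link form a Bernoulli percolation with parameter $1-e^{-\beta}$, and each loop stays in one cluster.
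Hence $\beta_c(u,d)\ge\beta_{\rm perc}(d):=-\log(1-p_c(\Z^d))$.
The expansion of $p_c$ in \cite{HS} gives
\begin{equation}\label{e:perc}
\beta_{\rm perc}(d)=\frac1{2d}+\frac{3}{2(2d)^2}+O(d^{-3}).
\end{equation}

\subsection{Known results}

\subsubsection{The case of trees}

Infinite cycles of the interchange process on regular trees were found by Angel \cite{Angel} and Hammond \cite{Hammond1,Hammond2}.
Bj\"ornberg and Ueltschi treated all values of $u$ and identified the second order of the threshold.
Write
\[
\alpha(u)=1-u(1-u)-\tfrac16(1-u)^2 .
\]

\begin{theorem}[\cite{BU}]\label{t:BU}
On the rooted tree in which each vertex has $D$ children, the critical parameter is
$D^{-1}+\alpha(u)D^{-2}+o(D^{-2})$ as $D\to\infty$, uniformly in $u$.
\end{theorem}

Betz, Ehlert, Lees and Roth \cite{BELR} later obtained further terms on trees.
In the introduction of \cite{BU}, it is called a major open problem to show that the same formula, with $D=2d-1$, holds on the $d$-dimensional lattice.
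The simulations of \cite{BBBU} show a similar dependence on $u$ already for $d=3$.

\subsubsection{The case of the lattice}

For $u=1$, Elboim and Sly \cite{ES} proved that infinite cycles exist when $d\ge5$ and $\beta$ is large enough in terms of $d$.
Klippel \cite{Klippel} recently extended this to all $d\ge3$.
In the other direction, M\"uhlbacher \cite{Muhlbacher} proved that the loop threshold is strictly larger than the percolation threshold, and Betz, Klippel and Kraft \cite{BKK} quantified the gap.
These results do not determine the asymptotic behavior of $\beta_c(u,d)$ for large $d$.

\subsection{Our main results}

\paragraph{Result.}
We solve the problem of Bj\"ornberg and Ueltschi.
Set
\[
\beta_*(u,d)=\frac1{2d-1}+\frac{\alpha(u)}{(2d-1)^2}.
\]

\begin{theorem}\label{t:main}
There are absolute constants $C$ and $d_0$ such that the following holds for all $d\ge d_0$ and all $u\in[0,1]$.
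\begin{itemize}
\item If $\beta\le\beta_*(u,d)-d^{-3}(\log d)^C$, then almost surely all loops are finite.
\item If $\beta_*(u,d)+d^{-3}(\log d)^C\le\beta\le\frac{\log(2d)}{2d}$, then almost surely there is an infinite loop.
\end{itemize}
In particular,
\[
\beta_c(u,d)=\frac1{2d-1}+\frac{1-u(1-u)-\frac16(1-u)^2}{(2d-1)^2}+O\!\left(\frac{(\log d)^C}{d^3}\right).
\]
\end{theorem}

\paragraph{The gap with percolation.}
Write $\gamma(u)=\frac12u^2+\frac13(1-u)^2$, so that $\alpha(u)=\frac12+\gamma(u)$.
Theorem \ref{t:main} and \eqref{e:perc} give
\[
\lim_{d\to\infty}(2d)^2\big(\beta_c(u,d)-\beta_{\rm perc}(d)\big)=\gamma(u).
\]
The limit is smallest at $u=2/5$, where it equals $1/5$.

\paragraph{Open questions.}
Our proof does not show that there is a single transition inside the window of width $2d^{-3}(\log d)^C$.
It does not cover $\beta>\log(2d)/(2d)$, and it says nothing about loops of macroscopic length in a finite box.
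We expect the squares of the lattice to contribute to $\beta_c$ at order $d^{-3}$.

\paragraph{Organization of the paper.}
Section \ref{s:tools} fixes the notation.
Section \ref{s:main} reduces Theorem \ref{t:main} to two propositions and explains the plan.
The propositions are proved in Sections \ref{s:poly} and \ref{s:all}.

\section{Some tools and notations}\label{s:tools}

\subsection{Rescaling}

Set $\Delta=2d$ and $\lambda=\Delta\beta$.
From now on the circle is $\R/\lambda\Z$ and the links have intensity $1/\Delta$ on each edge.
If $\lambda\le1$, then $1-e^{-\beta}<1/\Delta\le p_c(\Z^d)$ and all loops are finite.
We therefore assume
\[
1\le\lambda\le\log\Delta .
\]
We always take $d$ larger than a suitable absolute constant.
We write $\tO(Z)$ for a quantity whose absolute value is at most $(\log\Delta)^cZ$ for some absolute constant $c$.
Distances in $\Z^d$ are graph distances.

\subsection{Arcs, strands and rings}

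The \emph{degree} of a site is the number of links on its $\Delta$ edges.
It is Poisson$(\lambda)$.
These links cut the circle of the site into the same number of \emph{arcs}.
The motion rule gives each oriented arc a successor.
Two arcs \emph{touch} if their sites are equal or neighbors.
Two sets of arcs touch if some arc of the first touches some arc of the second.
\begin{itemize}
\item A \emph{strand} is a sequence of distinct oriented arcs, each of which is the successor of the previous one.
The reversal of a strand is a strand.
\item A \emph{chain} is a concatenation of at most three strands without common arcs, in which consecutive arcs touch.
\item A \emph{ring} is a chain made of one or two strands whose last arc touches its first arc.
\end{itemize}
The \emph{length} of such an object is its number of arcs.
It \emph{starts} at the site of its first arc.
Set
\begin{align*}
s(n)&=\P[\text{some strand of length }n\text{ starts at }0],\\
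r(n)&=\P[\text{some ring of length }n\text{ starts at }0],\\
f(n)&=\P[\text{the loop of }(0,0)\text{ contains at least }n\text{ arcs}].
\end{align*}
A closed loop with $n$ arcs is a ring.
Therefore
\begin{equation}\label{e:fsr}
f(n)\le s(n),\qquad f(n)-f(n+1)\le r(n),\qquad \Theta=\lim_{n\to\infty}f(n).
\end{equation}

\subsection{Independence and mass transport}\label{s:indep}

Let $V\subset\Z^d$ be finite.
The strands, chains and rings whose sites lie in $V$, and the degrees of these sites, are determined by the links on the edges that meet $V$.
They are therefore independent of the objects whose sites are all at distance at least $2$ from $V$.

We also use the mass transport principle in the following form.
Take a translation covariant random family of objects, each with two marked sites.
The expected number of objects whose first mark is $0$ equals the expected number whose second mark is $0$.

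\subsection{A martingale inequality}

If $M$ is a martingale with $M_0=0$ and jumps bounded by $b$, then
\begin{equation}\label{e:freedman}
\P\big[\exists t:\ |M_t|\ge x\text{ and }\langle M\rangle_t\le v\big]\le2\exp\Big(-\frac{x^2}{2v+2bx}\Big).
\end{equation}
This is Freedman's inequality \cite{Freedman}; see \cite{vdG} for continuous time.

\section{Proof of Theorem \ref{t:main}}\label{s:main}

\subsection{Framework}

Set $K=786=6\cdot131$ and
\[
\kappa=\lambda-1-\frac{\lambda+\big(\frac12+\gamma(u)\big)\lambda^2}{\Delta}.
\]
The first proposition deals with lengths that are polynomial in the dimension.

\begin{prop}\label{p:poly}
There is an absolute constant $C_1$ such that, for all integers $n\in[\Delta^6,\Delta^K]$:
\begin{enumerate}
\item If $\kappa\le-(\log\Delta)^{C_1}\Delta^{-2}$, then $s(n)\le\Delta^{-K^2}$.
\item If $\kappa\ge(\log\Delta)^{C_1}\Delta^{-2}$, then $r(n)\le\Delta^{-K^2}$ and $f(\Delta^6)\ge\Delta^{-7}$.
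\end{enumerate}
\end{prop}

The second one carries such bounds to all lengths.

\begin{prop}\label{p:all}
\begin{enumerate}
\item If $s(n)\le n^{-K}$ for all $n\in[\Delta^6,\Delta^K]$, then the same bound holds for all $n\ge\Delta^6$.
\item If $f(\Delta^6)\ge\Delta^{-7}$ and $r(n)\le n^{-K}$ for all $n\in[\Delta^6,\Delta^K]$, then $r(n)\le n^{-K}$ for all $n\ge\Delta^6$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main} using Propositions \ref{p:poly} and \ref{p:all}]
On $[1,\log\Delta]$, the derivative of $\kappa$ with respect to $\lambda$ is at least $1/2$.
Moreover $\Delta\beta_*=1+(\frac32+\gamma(u))\Delta^{-1}+O(\Delta^{-2})$, so $\kappa=O(\Delta^{-2})$ at $\lambda=\Delta\beta_*$.
With $C=C_1+1$, the two hypotheses of the theorem therefore imply the two hypotheses of Proposition \ref{p:poly}.

In the first case $s(n)\to0$, so $\Theta=0$.
In the second case \eqref{e:fsr} gives
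$\Theta\ge\Delta^{-7}-\sum_{n\ge\Delta^6}n^{-K}>0$.
\end{proof}

\subsection{Plan and intuition}

\paragraph{Polynomial scales.}
We follow a loop and keep an account of the unexplored length on the sites already visited.
Each new site adds $\lambda$ to this account.
An edge with two links may cut off a part that the loop cannot reach; this is the mechanism identified in \cite{BU}.
The remaining balance grows at rate $\kappa$.
Squares of the lattice and other coincidences change this rate by $\tO(\Delta^{-2})$ only.

The balance is never very negative, which rules out long strands when $\kappa<0$.
It is close to zero after exploring a ring, which rules out long rings when $\kappa>0$.
This is a version of the usual comparison of a cluster with a branching process in high dimension, as in \cite{Kesten,Penrose}.

\paragraph{All scales.}
A long ring either contains many short rings that do not touch each other, or contains a ring with a long stretch that touches nothing else.
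The first alternative is unlikely by induction.
The second is unlikely because the endpoint of such a stretch is spread out in $d$ dimensions.

An induction on scales for the interchange process, involving pairs of trajectories, was introduced in \cite{ES}.
Ours is different and does not establish diffusive behavior.
The use of several disjoint defects is classical in multiscale analysis \cite{FS}.
Spreading an endpoint by local changes is in the spirit of \cite{DGHM} for the self-avoiding walk.

\section{Proof of Proposition \ref{p:poly}}\label{s:poly}

\subsection{The exploration}

\paragraph{Runs.}
A \emph{run} follows a loop at unit speed from a given point in a given direction.
It stops just after crossing a prescribed number of links, or earlier if it reaches a point that was already explored.
An \emph{exploration} consists of a run started on the site $0$, possibly followed by a second run.
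The second run starts on a site $z$, obtained by adding a prescribed vector of norm at most $1$ to the last site of the first run.
The starting times on the circle and the directions are deterministic.
At most $\Delta^K$ crossings are prescribed in total.
We index the exploration by the explored length $t$.

\paragraph{Open edges and the tree.}
The first time a run meets a link of some edge, we \emph{open} this edge, which means that we reveal all its links.
A site is \emph{visited} if a run started there or if it belongs to an open edge.

An opening is a \emph{birth} if it leads to an unvisited site, which becomes a child of the current site.
Otherwise the opened edge is a \emph{chord}.
If $z$ is unvisited when the second run starts, we make it a child of the last site of the first run, through a \emph{virtual} edge.
The visited sites thus form a tree $\cT$ rooted at $0$.

\paragraph{Rates.}
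Given the past, the links on an unopened edge $xy$ form a Poisson process of intensity $1/\Delta$ on the times that are unexplored at both $x$ and $y$.
Hence each edge at the current site is opened at rate at most $1/\Delta$.
Each edge leading to an unvisited site is opened at rate exactly $1/\Delta$.
In a birth from $x$, the additional links on the new edge form a Poisson process of intensity $1/\Delta$ on the unexplored times of $x$.

\subsection{Control of the geometry}

Set $G=\lceil(\log\Delta)^2\rceil$ and $R=5K^2$.
Let $\sigma$ be the first time at which one of the following occurs.
\begin{enumerate}
\item A site belongs to more than $G$ open edges, or an open edge has more than $G$ links.
\item Two visited sites are neighbors in $\Z^d$ and are at distance more than $4R$ in $\cT$.
\end{enumerate}
Before $\sigma$, balls of radius $4R$ in $\cT$ have size $\tO(1)$.
In particular, each visited site has $\tO(1)$ visited neighbors.

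\begin{lemma}\label{l:sigma}
We have $\P[\sigma<\infty]\le\Delta^{-4K^2}$.
\end{lemma}

\begin{proof}
At most $\Delta^K+2$ sites are visited.
The edges of a visited site $x$ are opened at rate at most $1$ while the run is at $x$, and at rate at most $1/\Delta$ while it is at a neighbor.
The total compensator is at most $2\lambda$.
So $G$ such openings occur with probability at most $(2\lambda)^G/G!$.
The number of additional links on an opened edge is dominated by a Poisson$(\lambda/\Delta)$ variable.
The first condition thus has probability smaller than any fixed power of $1/\Delta$.

Suppose that $\sigma$ is due to the second condition, for sites $x$ and $x'$.
From each of them, go up $2R$ generations in $\cT$, stopping earlier if their last common ancestor is reached.
This gives two descending paths, with top sites $p\ne p'$.
Say that $p'$ was visited after $p$.
Then $p'$ is not the last common ancestor, so its path has $2R$ edges.

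We describe the two paths by the ranks of $p$ and $p'$ in the order of visits, and by the ranks of the successive children.
There are $\tO(\Delta^{2K})$ descriptions.
Fix one.
From the time $p'$ is visited, follow the deepest visited site on each path.
These two sites make between $2R$ and $4R$ moves in total, and each move changes their distance in $\Z^d$ by $\pm1$.
The distance starts at $1$ or more and ends at $1$.
So it never exceeds $4R+1$, and at least $R$ moves decrease it.

At most one move is virtual.
Every other move is uniform among at least $\Delta/2$ unvisited neighbors, of which at most $4R+1$ decrease the distance.
The description is therefore realized with probability at most $2^{4R}((8R+2)/\Delta)^{R-1}$.
Summing over the descriptions proves the lemma.
\end{proof}

\subsection{Rare openings}

Let $T$ be the minimum of $\sigma$ and the duration of the exploration.
All processes are considered on $[0,T]$.

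We write $X\preceq X'$ if $X_t\le X'_t+M_t$ for all $t\le T$, for some martingale $M$ with $M_0=0$, jumps $\tO(1)$ and bracket $\langle M\rangle_t=\tO(t)$.
We write $X\simeq X'+\tO(Z)$ if $X-X'\preceq\tO(Z)$ and $X'-X\preceq\tO(Z)$.
Openings occur at rate at most $1$.
Hence a sum over openings of terms of size $\tO(1)$ differs from its compensator by such a martingale.

An open edge is \emph{multiple} if it has at least two links.
It is \emph{irregular} if it is multiple or is a chord.
We introduce three processes.
\begin{itemize}
\item $F_t$ counts the multiple edges, and the births whose edge is parallel to an earlier edge of $\cT$ within tree distance $4R$.
\item $S_t$ counts the chords, the edges with at least three links, and the multiple edges that share a site with an irregular edge opened earlier.
\item $w_t$ is the number of visited neighbors of the current site that are not its neighbors in $\cT$.
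\end{itemize}

\begin{lemma}\label{l:rare}
We have
\[
F\preceq\tO(t/\Delta),\qquad \int_0^tw=\tO(F_t+1),\qquad S\preceq\tO(t/\Delta^2+1/\Delta).
\]
\end{lemma}

\begin{proof}
The openings counted by $F$ occur at rate $\tO(1/\Delta)$.

Take two visited sites that are neighbors in $\Z^d$ but not in $\cT$, before $\sigma$.
The tree path between them has between $3$ and $4R$ edges and total displacement of norm $1$.
It therefore contains two parallel edges, and the later one is virtual or is counted by $F$.
An edge lies on $\tO(1)$ such paths.
So there are $\tO(F+1)$ such pairs, and each contributes at most $2\lambda$ to $\int w$.

Chords occur at rate at most $w_t/\Delta$, plus $1/\Delta$ while the run is on a site of the virtual edge.
Their number is thus $\preceq\tO((F+1)/\Delta)$.
Edges with at least three links occur at rate $\tO(\Delta^{-2})$.
The remaining edges counted by $S$ are multiple births from a site of an irregular edge.
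They occur at rate at most $\lambda/\Delta$, during a total time of at most $2\lambda$ per irregular edge.
Combining these bounds gives the last estimate.
\end{proof}

\subsection{The balance}

\paragraph{Definitions.}
Let $U_t$ be the total unexplored length on the visited sites.

Consider a birth whose edge $e=xy$ has exactly two links.
These two links alone split the circles of $x$ and $y$ into one or two loops, which we call the \emph{local loops} of $e$.
The run arrived along one of them.
Let $\Lambda_e$ be the other one, or the empty set if there is only one.
Let $W_t$ be the total length of the sets $\Lambda_e$ created up to time $t$.
The \emph{balance} is
\[
Y_t=U_t-W_t .
\]

\paragraph{Plain sites.}
A visited site is \emph{plain} if it belongs to no irregular edge and the second run has not started there.
On a plain site, the explored set is an interval whose closure contains all the revealed links.
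When the run is on this site, it is at an end of the interval and moves away from it.

This follows by induction.
A run can only come back to a plain site through an edge that is already open, hence through a point of the closed interval.
It then moves along unexplored points, so this point is an end.

\begin{lemma}\label{l:balance}
Let $\iota_t=2$ if the virtual edge exists at time $t$, and $\iota_t=1$ otherwise.
Then
\[
Y_t\simeq\lambda\iota_t+\kappa t+\tO\Big(\frac t{\Delta^2}+\frac{|Y_t|+1}{\Delta}\Big).
\]
\end{lemma}

\begin{proof}
Let $\rho_t$ be the unexplored length on the current site.
It decreases at unit speed while the run is on that site.
A site with unexplored length $\rho$ at time $t$ has therefore contributed $\int_\rho^\lambda x^j\,dx$ to $\int_0^t\rho^j$, and $\lambda-\rho$ to $t$.
Summing over the sites gives
\begin{equation}\label{e:rho}
\int_0^t\rho^j=\frac{\lambda^j}{j+1}\,t+\tO(U_t),\qquad j=1,2 .
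\end{equation}

\emph{The number of births.}
Let $N_t$ be the number of births, so that $U_t=\lambda(N_t+\iota_t)-t$.
Let $v_t=\tO(1)$ be the number of visited neighbors of the current site.
Births occur at rate $1-v_t/\Delta$.
Let $c_t$ be the number of earlier births from the current site.
Then $v_t=1+c_t+w_t$, except at the root and at the parent site of the virtual edge, where the error is at most $1$.

Each birth contributes to $\int c$ the time spent at the parent afterwards.
This is the value of $\rho$ at the birth, minus the length still unexplored at the parent.
A site has at most $G+1$ children, so by \eqref{e:rho},
\[
\int_0^tc=\sum_{\text{births}}\rho+\tO(U_t)\simeq\int_0^t\rho+\tO(U_t+t/\Delta)=\frac\lambda2\,t+\tO(U_t+t/\Delta).
\]
With Lemma \ref{l:rare} this yields
\begin{equation}\label{e:U}
U_t\simeq\lambda\iota_t+\Big(\lambda-1-\frac{\lambda+\lambda^2/2}\Delta\Big)t+\tO\Big(\frac t{\Delta^2}+\frac{U_t+1}\Delta\Big).
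\end{equation}

\emph{The lost length.}
Consider a birth from a plain site.
The unexplored part of this site is the interval of length $\rho$ just ahead of the run.
Suppose that the new edge has exactly one additional link, at distance $x\in(0,\rho)$ ahead.
Then $\Lambda_e$ has length $\lambda$ for two crosses, has length $2x$ for two double bars, and is empty otherwise.
The expected increment of $W$ at this birth is therefore
\[
\frac{e^{-\rho/\Delta}}\Delta\int_0^\rho\big(u^2\lambda+2(1-u)^2x\big)\,dx
=\frac{u^2\lambda\rho+(1-u)^2\rho^2}\Delta+\tO(\Delta^{-2}).
\]
At a birth from any other site, the expected increment is $\tO(1/\Delta)$.
The time spent on such sites is $\tO(F+S+1)$.
By \eqref{e:rho} and Lemma \ref{l:rare},
\begin{equation}\label{e:W}
W_t\simeq\frac{\gamma(u)\lambda^2}\Delta\,t+\tO\Big(\frac t{\Delta^2}+\frac{U_t+1}\Delta\Big).
\end{equation}
Finally $U\le|Y|+W$ and $W\le2\lambda F\preceq\tO(t/\Delta)$.
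Subtracting \eqref{e:W} from \eqref{e:U} proves the lemma.
\end{proof}

\subsection{Deterministic bounds on the balance}

The exploration \emph{follows} a strand or a ring if it has one run for each strand of this object, and each run starts inside the first arc of its strand, has its orientation, and stops on entering its last arc.
The exploration \emph{closes} if it consists of one run that returns to its starting point.

\begin{lemma}\label{l:det}
Assume that $\sigma=\infty$.
At the end of the exploration:
\begin{enumerate}
\item $Y\ge-\tO(S+1)$.
\item If the exploration follows a ring, then $|Y|=\tO(S+1)$.
\item If the exploration closes, then $|Y|=\tO(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi=1$ if there is a second run, and $\chi=0$ otherwise.
Call an irregular edge \emph{isolated} if it is a birth edge with exactly two links, shares no site with another irregular edge, and does not contain the starting site of the second run.
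When two irregular edges share a site, the later one is counted by $S$.
Hence the number of irregular edges that are not isolated is $\tO(S+\chi)$.

\emph{Lower bound.}
Let $e=xy$ be isolated, with $x$ the parent.
When $e$ is opened, $x$ is plain and $\Lambda_e$ is unexplored.
We claim that $\Lambda_e$ is never entered.

Crossing a link of $e$ keeps a run on the same local loop.
So a first entrance into $\Lambda_e$ must use another edge at $x$ or $y$, which is a birth edge with a single link.
Either this link was found by a run on $x$ or $y$, at a point reached earlier, or it is the link through which $x$ was born.
In both cases it lies outside $\Lambda_e$, which proves the claim.

Isolated edges are disjoint, so $U\ge W-\tO(S+\chi)$.

\emph{Upper bound.}
In cases 2 and 3, the sites traversed form a closed walk in $\Z^d$.
In case 2 this walk includes at most two \emph{junctions}, each going from the end of a run to the start of a run.
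Mark the following sites:
\begin{itemize}
\item the sites of the irregular edges that are not isolated;
\item the sites on the tree path between the two ends of a chord or of a junction.
\end{itemize}
These paths have at most $4R$ edges.
The number of marked sites is thus $\tO(S+1)$ in case 2 and $\tO(S)$ in case 3.

Let $x$ be an unmarked visited site, and let $e$ be an open edge at $x$ with a single link.
Then $e$ is an edge of $\cT$, and no chord or junction joins the two components of $\cT\setminus e$.
So the closed walk crosses $e$ a positive and even number of times.
A link offers two passages, and each is used at most once.
Both are therefore used, and the circle of $x$ is explored on both sides of the link.

It follows that the explored set of $x$ has no boundary point, except possibly at the links of an isolated edge.
If $x$ belongs to no isolated edge, its circle is fully explored.
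If $e$ is isolated and both its sites are unmarked, each local loop of $e$ is fully explored or not explored at all.
The unexplored part of these two sites is then contained in $\Lambda_e$.
Hence $U-W$ is at most $2\lambda$ times the number of marked sites.
\end{proof}

\subsection{Proof of the bounds on $s(n)$ and $r(n)$}

\paragraph{One exploration.}
Fix $n\in[\Delta^6,\Delta^K]$ and an exploration.
Apply \eqref{e:freedman} on the intervals $[0,j]$, for integers $j\le\lambda(\Delta^K+2)$, and use Lemma \ref{l:sigma}.
Outside an event of probability $2\Delta^{-4K^2}$, we have $\sigma=\infty$, and the finitely many martingales used here are all $\tO(\sqrt t+1)$.
We work outside this event.

Suppose that the exploration follows a strand or a ring of length $n$.
It crosses at least $n-2$ links, so it opens at least $(n-2)/(2G)$ edges.
The number of openings is $\preceq t$, so $T\ge\Delta^5$.
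In particular $\sqrt T+1\le T/\Delta^2$.
Lemmas \ref{l:rare} and \ref{l:balance} now give
\[
S_T=\tO(T/\Delta^2),\qquad |Y_T-\kappa T|\le\tO(T/\Delta^2)+\tfrac12|Y_T| .
\]
By the first item of Lemma \ref{l:det}, this forces $\kappa\ge-\tO(\Delta^{-2})$.
If the exploration follows a ring, the second item forces $|\kappa|=\tO(\Delta^{-2})$.

Take $C_1$ large.
Under the first hypothesis of the proposition, the exploration follows a strand of length $n$ with probability at most $2\Delta^{-4K^2}$.
Under the second hypothesis, the same bound holds for rings.

\paragraph{Union bound.}
Set $\epsilon=\Delta^{-K^2-K-5}$, and call an arc \emph{tiny} if it is an interval of length at most $\epsilon$.
A site carries at most $\lambda\epsilon$ tiny arcs on average.

Outside an event of probability $(2n+1)^de^{-\Delta^2}$, all sites within distance $n$ of $0$ have degree at most $\Delta^2$.
Consider the strands of length at most $n$ all of whose sites have degree at most $\Delta^2$.
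At most $2\Delta^2n$ of them end at a given site.
By mass transport, the probability that one of them starts at $0$ and ends within distance $1$ of a tiny arc is at most $2\Delta^2n(\Delta+1)\lambda\epsilon$.
So, outside an event of probability $\Delta^{-K^2-1}$, no strand of a ring of length $n$ starting at $0$ has a tiny first arc, and there is no tiny arc at $0$.

On the remaining event, every strand or ring of length $n$ starting at $0$ is followed by an exploration whose starting times lie on a fixed grid of mesh at most $\epsilon$.
We choose these times, the directions, the length of the first strand and the vector defining $z$.
There are at most $\Delta^{2K^2+3K+13}$ choices.
The union bound gives $s(n)\le\Delta^{-K^2}$ in the first case and $r(n)\le\Delta^{-K^2}$ in the second.

\subsection{Proof of the bound on $f(\Delta^6)$}

Take one run from $(0,0)$ with $\Delta^6$ prescribed crossings.
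Let $\cC$ be the event that it closes and $\sigma=\infty$.
On $\cC$ we have $|Y_T|=\tO(S_T)$ by Lemma \ref{l:det}.
In any case $|Y_T|=\tO(\Delta^6)$.
The time $T$ is bounded, so we may take expectations in Lemmas \ref{l:rare} and \ref{l:balance}.
We obtain
\[
1+\kappa\,\E[T]\le2\,\E|Y_T|+\tO\Big(\frac{\E[T]}{\Delta^2}+\frac1\Delta\Big)
\le\tO\Big(\frac{\E[T]}{\Delta^2}+\frac1\Delta+\Delta^6\,\P[\cC^c]\Big).
\]
For $C_1$ large, the term $\kappa\,\E[T]$ exceeds the first error term.
Hence $\P[\cC^c]\ge2\Delta^{-7}$.
On $\cC^c$, either $\sigma<\infty$ or the loop of $(0,0)$ has at least $\Delta^6$ arcs.
By Lemma \ref{l:sigma}, $f(\Delta^6)\ge\Delta^{-7}$.
This completes the proof of Proposition \ref{p:poly}.

\section{Proof of Proposition \ref{p:all}}\label{s:all}

\subsection{Framework}

\paragraph{Parameters.}
We argue by induction on the length.
Fix $n>\Delta^K$ and assume the required bound for all lengths in $[\Delta^6,n)$.
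Set
\[
\ell=\lfloor n^{1/130}\rfloor,\qquad m=\ell^{40},\qquad J=K+1 .
\]
Then $\ell\ge\Delta^6$ and $\ell^{130}\le n\le\ell^{131}$.
In particular $\ell^{-K}\le n^{-6}$.

\paragraph{Tame objects.}
An object is \emph{tame} if all its sites have degree at most $\ell$.
A chain of length $n$ starting at $0$ stays within distance $n$ of $0$.
The probability that some such chain is not tame is therefore at most
\begin{equation}\label{e:tame}
(2n+1)^de^{-\ell}\le n^{-K-1}.
\end{equation}
A strand is determined by its length and its first oriented arc.
So the number of tame chains of length at most $n$ that start at a given site is at most
\begin{equation}\label{e:chains}
\big(2\ell(\Delta+1)(n+1)\big)^3\le n^4 .
\end{equation}
Inside a tame object, an arc touches at most $(\Delta+1)\ell$ arcs.

\paragraph{Defects.}
In the first item of the proposition, a \emph{defect} is a tame strand of length $\ell$.
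In the second item, a \emph{defect} is a tame ring whose length lies in $[\ell,4m]$.

In both cases, the expected number of defects that pass within distance $2$ of a given site is at most
\begin{equation}\label{e:defect}
n\,\ell^{-K}\le n^{-5}.
\end{equation}
Indeed, at most $\ell^{43}$ defects of a given length start at a given site.
By induction, one exists with probability at most $\ell^{-K}$.
We sum over the length and use mass transport.
This gives the bound $(\Delta+1)^2(4m)^2\ell^{43}\ell^{-K}\le n\ell^{-K}$.

\subsection{Several defects along a chain}

\begin{lemma}\label{l:several}
With probability at least $1-n^{-K-1}$, no tame chain of length $n$ starting at $0$ contains the arcs of $J$ defects that pairwise do not touch.
\end{lemma}

\begin{proof}
Suppose that such a chain exists.
Order the defects $D_1,\dots,D_J$ by the first time the chain touches them.
Let $c_j$ be the initial part of the chain, up to just before it first touches $D_j$.
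If $c_j$ is empty, we say that it ends at $0$.
Then, for each $j$:
\begin{itemize}
\item $c_j$ is a tame chain starting at $0$, of length at most $n$;
\item $D_j$ passes within distance $2$ of the last site of $c_j$;
\item $D_j$ touches none of $c_1,\dots,c_j,D_1,\dots,D_{j-1}$.
\end{itemize}
Let $Z_j$ be the number of all sequences $(c_1,D_1,\dots,c_j,D_j)$ of chains and defects with these properties, with $Z_0=1$.

By \eqref{e:chains}, there are at most $n^4Z_{j-1}$ choices for the sequence up to $c_j$.
Group them according to the set $V$ of their sites and the last site of $c_j$.
The sites of $D_j$ are at distance at least $2$ from $V$.
By Section \ref{s:indep} and \eqref{e:defect}, $\E[Z_j]\le n^4n^{-5}\,\E[Z_{j-1}]$.
Hence $\E[Z_J]\le n^{-J}$.
\end{proof}

\begin{proof}[Proof of the first item of Proposition \ref{p:all}]
In a tame strand, a substrand of length $\ell$ touches at most $(\Delta+1)\ell^3$ substrands of length $\ell$.
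A tame strand of length $n$ therefore contains $J$ defects that pairwise do not touch.
By \eqref{e:tame} and Lemma \ref{l:several}, $s(n)\le2n^{-K-1}\le n^{-K}$.
\end{proof}

The rest of this section concerns the second item.

\subsection{The structure of a long ring}

A strand $(a_i)$ is \emph{clean} if $a_i$ and $a_j$ touch only when $|i-j|<\ell$.
A \emph{subring} of a ring $\Gamma$ is a ring whose strands are substrands, possibly reversed, of the strands of $\Gamma$.

Consider a ring of length greater than $4m$.
A \emph{free stretch} of this ring is a substrand of length $m+2\ell$ of one of its strands, with the following property.
Each of its $m$ central arcs touches no arc of the ring, except arcs of the same strand whose index differs from its own by less than $\ell$.
The central part is then clean, and it does not touch the part of the ring outside the stretch.

\begin{lemma}\label{l:structure}
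Let $\Gamma$ be a tame ring of length $n$.
Then either $J$ subrings of $\Gamma$ are defects that pairwise do not touch, or some subring of $\Gamma$ has a free stretch.
\end{lemma}

\begin{proof}
Assume that both alternatives fail.
Among the subrings that are defects, take a maximal family that pairwise do not touch.
Let $\cB$ be the set of arcs of $\Gamma$ that touch this family.
Then $|\cB|\le4mJ(\Delta+1)\ell\le\ell^{42}$.
By maximality, every subring that is a defect contains an arc of $\cB$.

Removing $\cB$ cuts $\Gamma$ into at most $\ell^{42}+2$ strands, which we call \emph{pieces}.
A subring that avoids $\cB$ and has length at least $\ell$ must have length greater than $4m$.

\emph{Each piece is clean.}
Otherwise, choose touching arcs $a_i,a_j$ of a piece with $j-i\ge\ell$ and $j-i$ minimal.
The subring $(a_i,\dots,a_j)$ has length greater than $4m$.
By minimality, $(a_i,a_j)$ is its only touching pair with index difference at least $\ell$.
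So it has a free stretch, a contradiction.

\emph{At most $\ell$ arcs of a piece touch another given piece.}
Let $(a_i)$ and $(b_j)$ be distinct pieces.
Call $(i,j)$ a \emph{contact} if $a_i$ touches $b_j$.
Two contacts $(i,j)$ and $(i',j')$ define a subring of length $|i-i'|+|j-j'|+2$.
It suffices to show that all these subrings have length less than $\ell$.

Otherwise, take a shortest one among those of length at least $\ell$.
Its length $L$ is greater than $4m$.
A contact between its two strands splits it into two subrings of the same kind, whose lengths add up to $L+2$.
By minimality, each of these lengths is less than $\ell$ or equal to $L$.
They cannot both be less than $\ell$, so they are $L$ and $2$.
Thus the two strands have no contacts other than the two at their ends.
The longer strand is clean and has more than $2m$ arcs.
It therefore contains a free stretch, a contradiction.

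\emph{Conclusion.}
Call an arc of $\Gamma$ \emph{bad} if it touches $\cB$ or touches a piece other than its own.
The number of bad arcs is at most $\ell^{44}+(\ell^{42}+2)^2\ell\le3\ell^{85}$.
Since $n\ge\ell^{130}$, some strand of $\Gamma$ has $m+2\ell$ consecutive arcs that are not bad.
They form a free stretch of $\Gamma$, a contradiction.
\end{proof}

\subsection{The endpoint of a clean strand}

Let $q$ be the supremum over $y\in\Z^d$ of the expected number of clean strands of length $m$ that start at $0$ and end at $y$.
The aim of this section is the following bound.

\begin{lemma}\label{l:endpoint}
We have $q\le\ell^{-4d}$.
\end{lemma}

\subsubsection{Staying in a half-space}

By \eqref{e:fsr}, the hypothesis on $f(\Delta^6)$ and the induction hypothesis,
\begin{equation}\label{e:long}
s(2\ell+2)\ge f(2\ell+2)\ge\Delta^{-7}-\sum_{j\ge\Delta^6}j^{-K}\ge\ell^{-2}.
\end{equation}

\begin{lemma}\label{l:half}
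Let $\nu\in\R^d$.
Follow the loop of $(0,0)$ in a given direction, starting with the arc that contains this point.
With probability at least $\ell^{-10}$, the first $\ell+1$ arcs are distinct and their sites lie in $\{x:\langle\nu,x\rangle\ge0\}$.
\end{lemma}

\begin{proof}
Call a strand of length $\ell+1$ \emph{good} if $\langle\nu,\cdot\rangle$ is minimal at its first site.
Every strand of length $2\ell+2$ contains a good strand, possibly after reversal: start from an arc where $\langle\nu,\cdot\rangle$ is minimal and go toward the farther end.
A good strand arises in this way from at most $4\ell+4$ longer strands.
By mass transport and \eqref{e:long}, the expected number of good strands starting at $0$ is at least $\ell^{-4}$.

On average, at most $2\lambda\ell^{-5}\le\ell^{-4}/2$ oriented arcs at $0$ are intervals shorter than $\ell^{-5}$.
So the oriented arcs at $0$ that begin a good strand have expected total measure at least $\ell^{-9}/2$.
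The model is invariant under rotations and reflections of the circle.
This expectation is therefore $2\lambda$ times the probability in the statement.
\end{proof}

\subsubsection{A process with finite memory}

We describe a strand $(a_1,\dots,a_k)$ by its orientation and by the $k+1$ links that bound its arcs.
Let $x_1,\dots,x_k$ be the sites of the arcs.
Let $x_0$ and $x_{k+1}$ be the other endpoints of the first and last links.
Let $\mu_k$ be the intensity measure of the strands of length $k$ starting at $0$.
The total mass of $\mu_1$ is $2\lambda$.

By the Mecke formula \cite{LP}, $\mu_{k+1}$ is obtained from $\mu_k$ by the following sub-Markov kernel $Q$.
Take the links of the given strand.
Add an independent Poisson configuration, from which we delete all links incident to the interiors of the arcs of the strand.
Append the successor of the last arc in this configuration, and kill the strand if this arc has already been used.

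The kernel $Q$ depends only on the arcs whose sites are within distance $1$ of $x_{k+1}$.
Define a process by drawing $a_1$ from $\mu_1/(2\lambda)$, and then applying $Q$ at each step to the last $\ell$ arcs only (to all arcs, if there are fewer).
On clean trajectories, the two kernels agree.
Hence, for this process,
\begin{equation}\label{e:memory}
q\le2\lambda\,\sup_y\P\big[(a_1,\dots,a_m)\text{ is defined and clean, and }x_m=y\big].
\end{equation}

Call $k>\ell$ a \emph{record} if $x_{k+1}$ is outside the convex hull of $x_{k-\ell},\dots,x_k$.

\begin{lemma}\label{l:record}
If $(a_1,\dots,a_m)$ is clean, every interval $[k_0,k_0+2\ell^3]$ with $\ell<k_0<m-2\ell^3$ contains a record.
\end{lemma}

\begin{proof}
Suppose that there is none.
On this interval, the positive integer
\[
H_k=\max_{k-\ell\le j\le k}\|x_j-x_{k_0}\|_2^2
\]
is nonincreasing in $k$, and $H_{k_0}\le\ell^2$.
By strict convexity, a site $x_j$ with $j>k$ can attain the value $H_k$ only if it is one of $x_{k-\ell},\dots,x_k$.
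By cleanness, this is impossible for $j\ge k+\ell$.
Hence $H_{k+2\ell}\le H_k-1$.
After $\ell^2$ such steps we reach a contradiction.
\end{proof}

\subsubsection{Trials}

\paragraph{Definition.}
We make a trial at the first record.
A trial started at time $k$ ends at time $k+\ell+5$.
The next trial starts at the first record from that time on.

Let a trial start at time $k$, and write $x=x_{k+1}$.
By a translation invariant rule, choose $\nu\ne0$ such that $\langle\nu,x\rangle>\langle\nu,x_j\rangle$ for $k-\ell\le j\le k$.
On each coordinate axis, choose a unit vector $e$ with $\langle\nu,e\rangle\ge0$.
Let $\cE$ be the set of these $d$ vectors, and let $e^*\in\cE$ satisfy $\langle\nu,e^*\rangle=\|\nu\|_\infty$.

The trial \emph{succeeds with choice} $e\in\cE$ if the following three conditions hold.
\begin{itemize}
\item The process is not killed during the trial.
\item The sites $x_{k+1},\dots,x_{k+6}$ are
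\[
x,\quad x+e^*,\quad x+2e^*,\quad x+2e^*+e,\quad x+3e^*+e,\quad y:=x+4e^*+e .
\]
\item We have $\langle\nu,x_j-y\rangle\ge0$ for $k+6\le j\le k+\ell+6$.
\end{itemize}

\paragraph{Which arcs can touch.}
A lattice step changes $\langle\nu,\cdot\rangle$ by at most $\|\nu\|_\infty$.
In a successful trial, the arcs $a_{k+2},a_{k+3},\dots$ therefore touch none of the arcs remembered at time $k$.
The six sites above form a path that is monotone in each coordinate, so only consecutive ones are neighbors.
The arcs from $a_{k+6}$ on touch none of $a_{k+1},\dots,a_{k+4}$.

\paragraph{Probability of success.}
Each of the five prescribed steps starts from a site with a single known link, and uses an edge on which nothing is known.
Since $\lambda\ge1$, it has probability at least $\Delta^{-1}\int_0^1e^{-t}dt\ge1/(2\Delta)$.

After these steps, the only information on the edges that meet the half-space $\{\langle\nu,\cdot-y\rangle\ge0\}$ comes from $a_{k+5}$.
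It consists of the link through which we enter $y$, and of the absence of some links at the site $y-e^*$, which is outside the half-space.
The arc $a_{k+5}$ and all later arcs are remembered until the end of the trial.
Consider the event of Lemma \ref{l:half}, seen from the entry point.
Deleting links at $y-e^*$ and adding the entry link do not alter the trajectory described by this event.
So, given the past, a trial succeeds with probability at least
\begin{equation}\label{e:success}
(2\Delta)^{-5}\ell^{-10}\ge\ell^{-11}.
\end{equation}

\paragraph{The choice is uniform.}
Take a successful trial with choice $e^*$.
Move the last link of $a_{k+3}$ to the edge in direction $e$, and translate everything after it by $e-e^*$.
This is a bijection onto the successful trials with choice $e$.
It preserves every transition density, because the pattern of touching arcs described above is the same for all $e\in\cE$.
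At the end of the trial, the remembered arcs are $a_{k+6},\dots,a_{k+\ell+5}$, and they have only been translated.

The process can therefore be built in two steps.
First sample it with the choice $e^*$ at each success.
Then, independently for each success, draw $e$ uniformly in the corresponding set $\cE$ and translate the later trajectory by $e-e^*$.

\subsubsection{Proof of Lemma \ref{l:endpoint}}

By Lemma \ref{l:record}, a clean trajectory of length $m=\ell^{40}$ completes at least $\ell^{36}$ trials.
Set $h=\ell^{24}$.
By \eqref{e:success} and Chernoff's bound, the probability that $\ell^{36}$ trials are completed with fewer than $h$ successes is at most $e^{-h}$.

We now drop the requirement of cleanness, and work on the event that $h$ successes are completed before time $m$.
Condition on everything except the choices made at the first $h$ successes.
Up to a constant vector, $x_m$ is then a sum of $h$ independent vectors.
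Each is supported by a uniformly chosen axis, with a sign that is prescribed for each axis.

For $i\le\lfloor d/2\rfloor$, let $h_i$ be the number of these vectors on the axes $2i-1$ and $2i$.
Outside an event of probability $de^{-h/(4d)}$, all $h_i$ are at least $h/d\ge\ell^{23}$.
Condition also on the pair of axes used by each vector.
The coordinates of index $2i-1$ of $x_m$ are then independent translates of Binomial$(h_i,1/2)$ variables.
The atoms of such a variable have mass at most $h_i^{-1/2}$.
By \eqref{e:memory},
\[
q\le2\lambda\Big(e^{-h}+de^{-h/(4d)}+\ell^{-23\lfloor d/2\rfloor/2}\Big)\le\ell^{-4d}.
\]
This proves Lemma \ref{l:endpoint}.

\subsection{Proof of the second item of Proposition \ref{p:all}}

Let $\Gamma$ be a tame ring of length $n$, and suppose that one of its subrings has a free stretch.
Let $c'$ be the central part of the stretch.
Let $c$ be the part of the subring outside the stretch, read from the end of the stretch around to its beginning.
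Then:
\begin{itemize}
\item $c$ is a nonempty tame chain of length at most $n$;
\item $c'$ is a clean strand of length $m$ that does not touch $c$;
\item $c'$ starts within distance $\ell+1$ of the last site of $c$, and ends within distance $\ell+1$ of the first site of $c$.
\end{itemize}
By \eqref{e:chains} and Section \ref{s:indep}, the expected number of pairs $(c,c')$ with these properties and with $c$ starting at $0$ is at most $n^4(2\ell+3)^{2d}q$.

A given arc belongs to at most $n^6$ tame rings of length $n$.
Indeed, such a ring, read from this arc, is one of the chains counted in \eqref{e:chains}, and it remains to choose where its strands begin.
We now use mass transport and Lemma \ref{l:endpoint}.
The probability that some tame ring of length $n$ starting at $0$ has a subring with a free stretch is at most
\[
n^{10}(2\ell+3)^{2d}\,\ell^{-4d}\le n^{10}\ell^{-d}\le n^{-K-1},
\]
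since $\ell^{131}\ge n$ and $d$ is large.

By Lemma \ref{l:structure}, a ring of length $n$ starting at $0$ can exist only on this event, on the event bounded in \eqref{e:tame}, or on the event excluded by Lemma \ref{l:several}.
Hence $r(n)\le3n^{-K-1}\le n^{-K}$.
This completes the induction, and with it the proof of Theorem \ref{t:main}.

\end{document}
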